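\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{vdef}{Definition}[section]
\newtheorem{lem}[vdef]{Lemma}
\newtheorem{prop}[vdef]{Proposition}
\newtheorem{cor}[vdef]{Corollary}
\newtheorem{thm}[vdef]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[vdef]{Remark}
\newtheorem{ex}[vdef]{Example}

\newcommand{\F}{\mathcal{F}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Splitting of foliations with trivial first Chern class\\
and zeros of Poisson structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a regular holomorphic foliation $\F$ with $c_1(\F)=0$ on a compact
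K\"ahler manifold has a complementary holomorphic foliation and a torsion
canonical bundle. If $\F$ is allowed singularities, it suffices that the closure
of one leaf avoids them. For Poisson structures we show that the tangent bundle
always splits off a symplectic factor whose rank is the minimal rank of the
bivector. In particular every Poisson structure on a Fano manifold has a zero,
as Bondal's conjecture predicts, and there is one in the closure of each
symplectic leaf. The proof filters forms by the conormal ideal and shows that a
single transgression class vanishes. The analytic input is that a K\"ahler
manifold of bounded geometry with nef Ricci class is amenable.
\end{abstract}

\section{Introduction}

This paper is about holomorphic foliations with vanishing first Chern class on
compact K\"ahler manifolds. Examples are linear foliations on tori, the fibres
of a projection $Y\times Z\to Z$ with $Y$ Calabi--Yau, and the symplectic
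foliation of a regular Poisson structure. One expects regular foliations of this
kind to obey an analogue of the Beauville--Bogomolov theorem,
see~\cite{LPT,Dru,DPPT2}. Two of the expected properties are the following.
\begin{description}
\item[Splitting.] There is a regular foliation $\mathcal H$ such that
$T_X=T_\F\oplus T_{\mathcal H}$.
\item[Abundance.] Some positive power of the canonical bundle $K_\F$ is trivial.
\end{description}

Touzet~\cite{Tou} described the foliations of codimension one. Loray, Pereira
and Touzet~\cite[Section~5]{LPT} obtained the splitting when $K_X$ is
pseudo-effective, using a theorem of Demailly~\cite{Dem}, and also when $\F$ has
a compact leaf. Druel~\cite{Dru} treated codimension two on projective manifolds
whose canonical class is not nef. Druel, Pereira, Pym and Touzet~\cite{DPPT2}
treated foliations with numerically flat tangent bundle. As far as we know, the
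general case has remained open. The difficulty lies with uniruled manifolds and
non-compact leaves. We prove both properties with no restriction on the rank, the
leaves or the compact K\"ahler manifold, see Theorem~\ref{thm:foliation}. The
foliation may even be singular a priori, provided one leaf stays away from the
singular set.

\smallskip

The same difficulty occurs in Poisson geometry. Bondal~\cite{Bon,Bea}
conjectured that, for a Poisson structure $\pi$ on a Fano manifold $X$ and for
$2k<\dim X$, the locus where $\pi$ has rank at most $2k$ has a component of
dimension greater than $2k$. This was proved by Polishchuk~\cite{Pol} in
dimension three and by Gualtieri and Pym~\cite{GP} in dimension four. Dimension
five has been announced in~\cite{DPPT3}. In arbitrary dimension, to our
knowledge, it was not known whether these loci are non-empty, that is, whether
$\pi$ must vanish somewhere. We show that it must, on any compact K\"ahler
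manifold without holomorphic $2$-forms, and that the closure of every symplectic
leaf contains a zero (Corollary~\ref{c:zeros}). This comes from a splitting
theorem valid for all compact K\"ahler Poisson manifolds,
Theorem~\ref{thm:Poisson}, which was obtained in~\cite{DPPT1} in the presence of
a compact leaf. We do not prove the dimension bound in Bondal's conjecture. Nor
do we address the other expected properties of foliations with $c_1=0$, such as
a product decomposition of the universal cover.

\smallskip

Our scheme has a parallel in the work of Ginot and Gr\"utzmann~\cite{GG} on Courant
algebroids. They filter a complex by the powers of the differential ideal
generated by the kernel of the anchor. This compares its cohomology with a
simpler ``naive'' cohomology, and the comparison is governed by a transgression.
For a regular Poisson structure the kernel of the anchor is the conormal bundle
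of the leaves. The corresponding filtration of forms is classical and exists for
any regular foliation, with leafwise cohomology as the naive theory. We show in
Section~\ref{s:ideal} that splitting and abundance both follow if the leafwise
holomorphic volume form has zero transgression. By a Hodge-theoretic argument
of~\cite{LPT}, this happens exactly when the leafwise K\"ahler volume form is
non-zero in naive cohomology.

On a compact leaf the last condition is Stokes' theorem. On a non-compact leaf
the volume form can be the differential of a bounded form, as it is on the
hyperbolic plane, and this is what has to be excluded. We do so in
Theorem~\ref{thm:amenable}. Following Demailly, Peternell and
Schneider~\cite{DPS}, we solve a Monge--Amp\`ere equation to get a metric
$\omega+\ddb u$ with almost non-negative Ricci curvature, hence with slow volume
growth. They return to the metric $\omega$ by integrating over a compact
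manifold, which we cannot do. The new step is Lemma~\ref{l:weight}, where the
potential $u$ is put into the exponential weight used by Brooks~\cite{Bro}. The
resulting estimate does not depend on the size of $u$. It also gives invariant
transverse measures for foliations with nef anticanonical bundle
(Corollary~\ref{c:current}).

\smallskip

Section~\ref{s:defn} fixes definitions and puts foliations and Poisson
structures in a common setting. Section~\ref{s:ideal} introduces the spectral
sequence and the transgression class. Section~\ref{s:split} contains the
estimate and the theorem on foliations, and Section~\ref{s:Poisson} the results
on Poisson manifolds. The analytic facts that we quote are stated in
Appendix~\ref{app}.

\section{Foliations, Poisson structures and their leaves}\label{s:defn}

In the whole paper $X$ is a compact connected K\"ahler manifold of dimension
$n$, with K\"ahler form $\omega$. Chern classes are taken in $H^2(X,\R)$. We
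write $B^p$ for an open ball in $\C^p$.

\begin{vdef}[Foliation]
A foliation $\F$ of rank $p\ge1$ is a saturated coherent subsheaf
$T_\F\subset T_X$ of rank $p$ which is closed under the Lie bracket. Its singular
set $\Sing\F$ is the locus where $T_\F$ is not a subbundle, and $\F$ is regular
if this set is empty. Its canonical bundle is the line bundle
$K_\F=(\Lambda^pT_\F)^*$, and $c_1(\F)=-c_1(K_\F)$.
\end{vdef}

The leaves of $\F$ are those of its restriction to $X\setminus\Sing\F$. The
inclusion $T_\F\subset T_X$ defines a section
$v_\F\in H^0(X,\Lambda^pT_X\otimes K_\F)$ with no zero outside $\Sing\F$.
If $v_\F$ has no zero at all, then $\F$ is regular. Indeed, $v_\F$ is
decomposable everywhere by continuity, so it defines a subbundle of $T_X$. This
subbundle and $T_\F$ are saturated and agree generically, hence are equal.

A \emph{Poisson structure} is a section $\pi\in H^0(X,\Lambda^2T_X)$ with
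$[\pi,\pi]=0$. Its anchor is the map $\pi^\sharp:\Omega^1_X\to T_X$,
$a\mapsto\pi(a,\cdot)$, whose image at each point is the tangent space of the
symplectic leaf. The following notion covers both situations.

\begin{vdef}[Regular set]\label{d:regular}
A Pfaff field of rank $p\geq 1$ is a section $v\in H^0(X,\Lambda^pT_X\otimes N)$,
where $N$ is a holomorphic line bundle. A non-empty compact subset $Y\subset X$
is a regular set of $v$ if each of its points lies in a holomorphic chart
$(z,t):U\cong B^p\times B^{n-p}$ such that
\begin{enumerate}
\item $Y\cap U=B^p\times T$ for some subset $T\subset B^{n-p}$;
\item at every point of $Y\cap U$, the value of $v$ is a non-zero multiple of
$\partial_{z_1}\wedge\dots\wedge\partial_{z_p}$.
\end{enumerate}
\end{vdef}

The plaques $B^p\times\{t\}$, $t\in T$, are integral manifolds of the plane
field that $v$ defines on $Y$. So they glue to connected immersed complex
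submanifolds of $X$, the \emph{leaves} of $Y$.

\begin{lem}\label{l:regular}
\begin{enumerate}
\item If the closure of a leaf of a foliation $\F$ does not meet $\Sing\F$, then
this closure is a regular set of $v_\F$.
\item Let $S$ be a symplectic leaf of a Poisson structure $\pi$, and let $2l$ be
the minimum of the rank of $\pi$ on $\overline S$. If $l\ge1$, the set $Y$ of
points of $\overline S$ where the rank is $2l$ is a regular set of
$\pi^l\in H^0(X,\Lambda^{2l}T_X)$.
\end{enumerate}
\end{lem}
\begin{proof}
In a foliation chart a leaf is a union of plaques, and so is its closure. This
gives the first claim.

In the second, $Y$ is compact because the rank is lower semicontinuous. By
Weinstein's splitting theorem~\cite{Wei}, which holds in the holomorphic
category~\cite[Chapter~1]{LPV}, each point of $Y$ has a chart
$U\cong B^{2l}\times B^{n-2l}$ in which
$$\pi=\sum_{j=1}^l\partial_{z_{2j-1}}\wedge\partial_{z_{2j}}+\pi',$$
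with $\pi'$ a bivector in the variables $t$ alone. Each slice
$B^{2l}\times\{t\}$ lies in one symplectic leaf. Hence
$\overline S\cap U=B^{2l}\times T'$ for some $T'$, and $Y\cap U=B^{2l}\times T$
with $T=\{t\in T':\pi'(t)=0\}$. On this set
$\pi^l=l!\,\partial_{z_1}\wedge\dots\wedge\partial_{z_{2l}}$.
\end{proof}

Bounded geometry and the space $C_b^\infty$ are defined in Appendix~\ref{app}.
We write $\Theta_h$ for the real curvature form of a Hermitian line bundle
$(N,h)$, so that $\Theta_h=-\ddb\log|s|_h^2$ for a local holomorphic frame $s$.

\begin{lem}\label{l:leaf}
Let $M$ be a leaf of a regular set of $v$, and $\omega_M$ the restriction of
$\omega$. Then $(M,\omega_M)$ has bounded geometry. For any smooth Hermitian
metric $h$ on $N$, the function $f=\log|v|^2$ belongs to $C^\infty_b(M)$ and
\begin{equation}\label{eq:Ric}
\Ric(\omega_M)+\ddb f=-\Theta_h|_M .
\end{equation}
\end{lem}
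\begin{proof}
Cover the regular set $Y$ by finitely many open sets, each relatively compact in
a chart as in Definition~\ref{d:regular}. There is then $r>0$ such that every
point of $M$ is the centre of a $z$-ball of radius $r$ in a plaque, and all these
balls lie in fixed compact subsets of the charts. On them the coefficients
$g_{j\bar k}$ of $\omega_M$ are uniformly positive definite with uniformly
bounded derivatives of each order. The derivatives of $f$ are bounded as well,
since $\log|v|^2$ is smooth near $Y$.

On a plaque we have
$v=\varphi\,\partial_{z_1}\wedge\dots\wedge\partial_{z_p}\otimes s$ with
$\varphi$ holomorphic and nowhere zero. So
$|v|^2=|\varphi|^2|s|_h^2\det(g_{j\bar k})$. Applying $\ddb\log$
gives~\eqref{eq:Ric}.
\end{proof}

\section{The conormal ideal spectral sequence}\label{s:ideal}

\subsection{The transgression class}

Let $\F$ be a regular foliation of rank $p$ with conormal bundle
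$C\subset\Omega_X^1$. If $\F$ is the symplectic foliation of a Poisson structure
of constant rank, then $C=\ker\pi^\sharp$. The ideal $I\subset\Omega_X^\bullet$
generated by $C$ is a differential ideal, by the Frobenius condition, and plays
the part of the naive ideal of~\cite{GG}. Its powers filter $\Omega^m_X$ with
quotients $\Lambda^aC\otimes\Lambda^{m-a}T_\F^*$. So for each $m$ and each line
bundle $L$ there is a spectral sequence
\begin{equation}\label{eq:SS}
E_1^{a,b}=H^{a+b}(X,\Lambda^aC\otimes\Lambda^{m-a}T_\F^*\otimes L)
\Longrightarrow H^{a+b}(X,\Omega^m_X\otimes L).
\end{equation}
For $m=p$ its edge homomorphisms
$$H^b(X,\Omega^p_X\otimes L)\longrightarrow E_1^{0,b}=H^b(X,K_\F\otimes L)$$
are given by contraction with $v_\F$.

Take $L=K_\F^{-1}$. The element $1\in E_1^{0,0}=H^0(X,\Oo_X)$ is the leafwise
holomorphic volume form. Its image under the connecting map of
$$0\to (I\cap\Omega^p_X)\otimes K_\F^{-1}\to\Omega_X^p\otimes K_\F^{-1}
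\to\Oo_X\to0$$
is the \emph{transgression class}
$T(\F)\in H^1(X,(I\cap\Omega^p_X)\otimes K_\F^{-1})$. It vanishes if and only
if $1$ is in the image of the edge homomorphism. We shall compare this with the
image of $[\omega^p]$ under the edge homomorphism for $L=\Oo_X$ and $b=p$.

Both questions make sense for any Pfaff field $v$ of rank $p$. For forms $a$ of
type $(p,0)$ and $b$ of type $(0,q)$, put
$\iota_v(a\wedge b)=\langle a,v\rangle\,b$. As $v$ is holomorphic, $\iota_v$
commutes with $\bar\partial$ up to sign.

\begin{vdef}\label{d:dual}
The volume class of $v$ is $e(v)=[\iota_v\omega^p]\in H^p(X,N)$. A dual form of
$v$ is a section $\Omega\in H^0(X,\Omega_X^p\otimes N^{-1})$ with
$\langle\Omega,v\rangle=1$.
\end{vdef}

Thus a regular foliation has $T(\F)=0$ exactly when $v_\F$ has a dual form.

\subsection{Dual forms}

The arguments of this subsection are those of~\cite[Section~5]{LPT}. We give
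them in full, in the generality that we need.

If $c_1(N)=0$, the $\partial\bar\partial$-lemma provides a flat Hermitian metric
on $N$, and the K\"ahler identities hold for forms with values in $N$ or
$N^{-1}\cong\overline N$. Hence holomorphic forms with values in $N^{-1}$ are
closed. Moreover, conjugation identifies $H^0(X,\Omega^p_X\otimes N^{-1})$ with
the space of harmonic $N$-valued $(0,p)$-forms.

\begin{prop}\label{p:Hodge}
Assume $c_1(N)=0$. Then $v$ has a dual form if and only if $e(v)\neq0$.
\end{prop}
\begin{proof}
In a unitary coframe at a point,
$\omega^p=p!\,i^{p^2}\sum_{|J|=p}dz_J\wedge d\bar z_J$. So
$\iota_v\omega^p=p!\,i^{p^2}\sum_J v^J\,d\bar z_J$. For
$\Omega\in H^0(X,\Omega^p_X\otimes N^{-1})$, the pointwise Hermitian product of
$\iota_v\omega^p$ with $\overline\Omega$ is therefore
$p!\,i^{p^2}\langle\Omega,v\rangle$. The function $\langle\Omega,v\rangle$ is
holomorphic, hence constant. Now $e(v)\ne0$ if and only if $\iota_v\omega^p$ is
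not $L^2$-orthogonal to all harmonic forms. This holds if and only if
$\langle\Omega,v\rangle\ne0$ for some $\Omega$.
\end{proof}

For the next statement we use the theorem of Green--Lazarsfeld, Simpson and
Wang, in the K\"ahler form of~\cite{Wan}: for all $p,q,m$, the set of
$L\in\Pic^0(X)$ with $\dim H^q(X,\Omega^p_X\otimes L)\ge m$ is a finite union of
translates of subtori by torsion points.

\begin{prop}\label{p:torsion}
If $c_1(N)=0$ and $v$ has a dual form, then $N$ is torsion.
\end{prop}
\begin{proof}
The bundle $N$ comes from a unitary character of $H_1(X,\Z)$, and we must show
that this character has finite order. It is the product of a character of finite
order and one that is trivial on the torsion subgroup. After a finite \'etale
cover we may therefore assume that $N\in\Pic^0(X)$.

Let $m=h^0(X,\Omega^p_X\otimes N^{-1})$. Let $A$ be an irreducible component
through $N^{-1}$ of the locus where $h^0(X,\Omega^p_X\otimes L)\ge m$. It is a
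torsion translate of a subtorus. By semicontinuity, $h^0$ equals $m$ on a
neighbourhood of $N^{-1}$ in $A$. By Grauert's theorem, the dual form extends to
a holomorphic family of sections $\Omega_L$ of $\Omega_X^p\otimes L$, for
$L\in A$ near $N^{-1}$.

For such $L$, close enough to $N^{-1}$, the section $\langle\Omega_L,v\rangle$ of
$N\otimes L$ has no zero. Hence $L\cong N^{-1}$. So $A$ is a single point, which
is a torsion point.
\end{proof}

\begin{prop}\label{p:complement}
Let $\F$ be a foliation with $c_1(\F)=0$ such that $v_\F$ has a dual form. Then
$\F$ is regular, and $T_X=T_\F\oplus T_{\mathcal H}$ for an involutive
holomorphic subbundle $T_{\mathcal H}$.
\end{prop}
\begin{proof}
Let $\Omega$ be the dual form. Since $v_\F$ has no zero, $\F$ is regular. The
restriction of $\Omega$ to $T_\F$ is a twisted volume form. So for each
$\xi\in T_X$ there is a unique $P\xi\in T_\F$ such that $\iota_{P\xi}\Omega$ and
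$\iota_\xi\Omega$ agree on $T_\F$. The map $P$ is a holomorphic projection onto
$T_\F$. Put $T_{\mathcal H}=\ker P$.

The twisted form $\Omega(P\,\cdot,\dots,P\,\cdot)$ is holomorphic, hence closed.
Its kernel is $T_{\mathcal H}$, which is therefore involutive.
\end{proof}

\section{Foliations with trivial first Chern class}\label{s:split}

It remains to prove that $e(v)\ne0$. This will be done on a single leaf.

\subsection{Amenability of the leaves}

In this subsection $(M,\omega)$ is a complete connected K\"ahler manifold of
dimension $p$. Norms, integrals and the Laplace--Beltrami operator
$\Delta=\dv\operatorname{grad}$ refer to the Riemannian metric of $\omega$. With
this convention $\tr_\omega(\ddb u)=\frac12\Delta u$.

\begin{lem}\label{l:weight}
Let $u$ be a smooth real function such that $u$, $|du|$ and $\Delta u$ are
bounded and $\omega'=\omega+\ddb u$ is positive. Let $\rho$ be the distance to a
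fixed point for the metric $\omega'$. Let $\delta>0$ be such that
$e^{-\delta\rho}$ is integrable. Then the function
$$w=\exp\Big(\frac{\delta^2}{4}\,u-\delta\rho\Big)$$
is locally Lipschitz and integrable, and
\begin{equation}\label{eq:Fisher}
\int_M\frac{|dw|^2}{w}\ \le\ p\,\delta^2\int_M w .
\end{equation}
\end{lem}
\begin{proof}
Put $\tau=\tr_\omega\omega'=p+\frac12\Delta u$, a bounded positive function. The
eigenvalues of $\omega'$ with respect to $\omega$ are positive, so
$\omega'\le\tau\omega$. Since $\rho$ is $1$-Lipschitz for $\omega'$, it is
Lipschitz for $\omega$ and
\begin{equation}\label{eq:rho}
|d\rho|^2\le\tau\qquad\text{almost everywhere.}
\end{equation}
Let $\psi=\log w$. Then $|d\psi|$ is bounded, and $w$ is integrable because $u$
is bounded. Lemma~\ref{l:Stokes} applies to the vector field
$w\operatorname{grad}u$ and gives
\begin{equation}\label{eq:Green}
\int_M w\,\langle d\psi,du\rangle=-\int_M w\,\Delta u=2\int_M w\,(p-\tau).
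\end{equation}
From $d\psi=\frac{\delta^2}4du-\delta\,d\rho$ and~\eqref{eq:rho} we get
$$|d\psi|^2=\frac{\delta^2}4\langle d\psi,du\rangle
-\delta\langle d\psi,d\rho\rangle
\le\frac{\delta^2}4\langle d\psi,du\rangle+\frac12|d\psi|^2
+\frac{\delta^2}2\tau .$$
Multiply by $w$, integrate and use~\eqref{eq:Green}. The terms in $\tau$ cancel:
$$\frac12\int_M w\,|d\psi|^2\le\frac{\delta^2}2\int_M w\,(p-\tau)
+\frac{\delta^2}2\int_M w\,\tau=\frac{p\,\delta^2}2\int_M w .$$
This is~\eqref{eq:Fisher}.
\end{proof}

\begin{rem}
The bounds on $u$ only justify the integrations. They do not appear
in~\eqref{eq:Fisher}. This is essential, since we shall have no uniform control
of $u$ as $\delta\to0$.
\end{rem}

\begin{thm}[Amenability]\label{thm:amenable}
Let $(M,\omega)$ have bounded geometry. Assume that for every $\varepsilon>0$
there is a real function $f\in C_b^\infty(M)$ with
$\Ric(\omega)+\ddb f\ge-\varepsilon\omega$. Then for every $\delta>0$ there is a
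positive locally Lipschitz function $w_\delta$ with
$$\int_M w_\delta=1,\qquad\int_M|dw_\delta|\le\sqrt p\,\delta .$$
In particular, $\omega^p$ is not the differential of a bounded smooth form.
\end{thm}
\begin{proof}
Take $\varepsilon=\delta^2/(2p)$ and the corresponding function $f$. By
Theorem~\ref{thm:CY} there is a smooth function $u$, with $u$, $|du|$ and
$\Delta u$ bounded, such that $\omega'=\omega+\ddb u$ is uniformly equivalent to
$\omega$ and
$$(\omega')^p=e^{\varepsilon u-f}\omega^p .$$
The metric $\omega'$ is complete, and
$$\Ric(\omega')=\Ric(\omega)+\ddb f-\varepsilon\,\ddb u
\ge-\varepsilon\omega-\varepsilon\,\ddb u=-\varepsilon\omega' .$$
By Bishop's comparison theorem in real dimension $2p$, the $\omega'$-ball of
radius $R$ has $\omega'$-volume $O(e^{R\sqrt{(2p-1)\varepsilon}})$. The same
bound holds for its $\omega$-volume, with another constant. Since
$\sqrt{(2p-1)\varepsilon}<\delta$, the function $e^{-\delta\rho}$ is integrable.

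Let $w_\delta$ be the function of Lemma~\ref{l:weight} divided by its integral.
The Cauchy--Schwarz inequality and~\eqref{eq:Fisher} give
$\int_M|dw_\delta|\le\sqrt p\,\delta$.

Finally, let $\beta$ be a smooth $(2p-1)$-form such that $\beta$ and $d\beta$ are
bounded. By Lemma~\ref{l:Stokes},
\begin{equation}\label{eq:almostclosed}
\Big|\int_M w_\delta\,d\beta\Big|=\Big|\int_M dw_\delta\wedge\beta\Big|
\le\sqrt p\,\delta\,\sup|\beta| .
\end{equation}
If $d\beta=\omega^p$, the left-hand side equals $p!$ for every $\delta$. This is
impossible for small $\delta$.
\end{proof}

\subsection{Vanishing of the transgression}

We return to the compact manifold $X$. The line bundle $N^{-1}$ is \emph{nef} if
for every $\varepsilon>0$ there is a smooth metric $h$ on $N$ with
$-\Theta_h\ge-\varepsilon\omega$. This holds when $c_1(N)=0$. By
Lemma~\ref{l:leaf}, if $N^{-1}$ is nef then Theorem~\ref{thm:amenable} applies to
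every leaf of a regular set of $v$.

\begin{prop}\label{p:volume}
If $N^{-1}$ is nef and $v$ has a regular set, then $e(v)\neq0$.
\end{prop}
\begin{proof}
Suppose that $\iota_v\omega^p=\bar\partial\gamma$, where $\gamma$ is a smooth
$N$-valued $(0,p-1)$-form on $X$. Let $M$ be a leaf of the regular set. Along
$M$, the field $v$ is a holomorphic frame of $\Lambda^pT_M\otimes N$. Let
$\Omega_M$ be the dual frame of $K_M\otimes N^{-1}$. Its norm is $1/|v|$, which
is bounded because the regular set is compact.

Since $v$ is tangent to $M$, contraction with $v$ commutes with restriction to
$M$. Therefore
$$\omega_M^p=\Omega_M\wedge(\iota_v\omega^p)|_M
=\Omega_M\wedge\bar\partial(\gamma|_M)
=(-1)^p\,d\big(\Omega_M\wedge\gamma|_M\big).$$
The last equality holds because $\Omega_M\wedge\gamma|_M$ is a scalar form of
type $(p,p-1)$ on a manifold of dimension $p$. This form is bounded, which
contradicts Theorem~\ref{thm:amenable}.
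\end{proof}

\begin{thm}\label{thm:Pfaff}
Let $v\in H^0(X,\Lambda^pT_X\otimes N)$ be a Pfaff field with $c_1(N)=0$ which
has a regular set. Then $v$ has a dual form. In particular $v$ vanishes nowhere
and $N$ is torsion.
\end{thm}
\begin{proof}
Combine Propositions~\ref{p:volume}, \ref{p:Hodge} and~\ref{p:torsion}.
\end{proof}

We can now prove splitting and abundance.

\begin{thm}\label{thm:foliation}
Let $\F$ be a holomorphic foliation with $c_1(\F)=0$ on a compact K\"ahler
manifold $X$. Assume that $\F$ is regular or, more generally, that the closure of
some leaf does not meet $\Sing\F$. Then
\begin{enumerate}
\item $\F$ is regular and $T(\F)=0$;
\item $T_X=T_\F\oplus T_{\mathcal H}$ for an involutive holomorphic subbundle
$T_{\mathcal H}$;
\item $K_\F$ is torsion;
\item all the spectral sequences~\eqref{eq:SS} degenerate at $E_1$.
\end{enumerate}
\end{thm}
\begin{proof}
By Lemma~\ref{l:regular} and Theorem~\ref{thm:Pfaff}, the field $v_\F$ has a dual
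form and $K_\F$ is torsion. The first two claims follow from
Proposition~\ref{p:complement}. The splitting of $T_X$ identifies the filtered
bundle $\Omega^m_X$ with its associated graded, which gives the last one.
\end{proof}

\begin{cor}\label{c:RC}
Let $X$ be simply connected with $H^0(X,\Omega^p_X)=0$, for instance projective
and rationally connected. If $\F$ is a foliation of rank $p$ on $X$ with
$c_1(\F)=0$, then $\F$ is singular, and the closure of every leaf meets
$\Sing\F$.
\end{cor}
\begin{proof}
The flat bundle $K_\F$ is trivial, so $v_\F$ cannot have a dual form.
\end{proof}

When the anticanonical bundle is only nef, the weights $w_\delta$ still yield
closed currents. The passage to the limit is the one used by Plante~\cite{Pla}
for leaves of subexponential growth. By Sullivan~\cite{Sul}, the currents
obtained are the same thing as holonomy-invariant transverse measures.

\begin{cor}\label{c:current}
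Let $\F$ be a foliation of rank $p$ with $K_\F^{-1}$ nef, and $M$ a leaf whose
closure does not meet $\Sing\F$. Then $\overline M$ supports a non-zero closed
positive current of bidimension $(p,p)$ directed by $\F$.
\end{cor}
\begin{proof}
The currents $\varphi\mapsto\int_M w_\delta\,\varphi|_M$ are positive, directed
by $\F$ and supported in $\overline M$. They all take the value $p!$ on
$\omega^p$. Hence they have a non-zero weak limit along some sequence
$\delta\to0$. This limit is closed by~\eqref{eq:almostclosed}.
\end{proof}

\begin{ex}
The K\"ahler hypothesis cannot be dropped from Theorem~\ref{thm:foliation}. A
primary Kodaira surface is a principal elliptic bundle over an elliptic curve.
Its fibres form a regular foliation with trivial tangent bundle. A complement
would give a holomorphic $1$-form which is non-zero on the fibres. But all
holomorphic $1$-forms on this surface come from the base.
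\end{ex}

\section{Poisson manifolds}\label{s:Poisson}

The symplectic foliation of a Poisson structure is usually singular, and its
canonical bundle need not be trivial. However, Theorem~\ref{thm:Pfaff} applies to
the leaves of smallest dimension.

We need one fact about gauge transformations~\cite{SW}. For a $2$-form $\sigma$
write $\sigma^\flat(\xi)=\sigma(\cdot,\xi)$. If $\pi$ is Poisson, $\sigma$ is
closed and $1+\pi^\sharp\sigma^\flat$ is invertible, then
$(1+\pi^\sharp\sigma^\flat)^{-1}\pi^\sharp$ is the anchor of a Poisson structure.
This expresses that closed $2$-forms are symmetries of the standard Courant
algebroid, and it holds equally for holomorphic tensors.

\begin{thm}\label{thm:Poisson}
Let $\pi$ be a holomorphic Poisson structure on a compact K\"ahler manifold $X$,
and let $2k$ be the minimum of its rank.
\begin{enumerate}
\item The closure of every symplectic leaf contains a point where $\pi$ has
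rank $2k$.
\item There are decompositions $T_X=F\oplus H$ and $\pi=\pi_F+\pi_H$ with the
following properties. The holomorphic subbundles $F$ and $H$ are involutive, and
$F$ has rank $2k$. The bivectors $\pi_F\in H^0(X,\Lambda^2F)$ and
$\pi_H\in H^0(X,\Lambda^2H)$ are commuting Poisson structures. The first is
non-degenerate on $F$, and its inverse is a closed holomorphic $2$-form
$\sigma_F$ on $X$ with kernel $H$. The second has a zero.
\end{enumerate}
\end{thm}
\begin{proof}
Let $S$ be a symplectic leaf and $2l\ge2k$ the minimum of the rank on
$\overline S$. If $l=0$, then $k=0$. If $l\ge1$, Lemma~\ref{l:regular} and
Theorem~\ref{thm:Pfaff} give a form $\Omega\in H^0(X,\Omega_X^{2l})$ with
$\langle\Omega,\pi^l\rangle=1$. Then $\pi^l$ vanishes nowhere, so $l=k$. This
proves the first claim.

The second claim is trivial for $k=0$. Let $k\ge1$ and let $\Omega$ be as above.
The deduction of the splitting from $\Omega$ follows~\cite{DPPT1}. Define a
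holomorphic $2$-form $\sigma$ and an endomorphism $\theta$ of $T_X$ by
$$\sigma(\xi,\eta)=k\,\langle\Omega,\xi\wedge\eta\wedge\pi^{k-1}\rangle,
\qquad\theta=\pi^\sharp\sigma^\flat .$$
At a point of rank $2k$, write $\pi=\sum_{j=1}^k a_j\wedge b_j$, where the
$a_j,b_j$ form a basis of the image $V$ of $\pi^\sharp$. Since
$a_j\wedge b_j\wedge\pi^{k-1}=\pi^k/k$, we have $\sigma(a_j,b_j)=1$. The form
$\sigma$ vanishes on the other pairs of basis vectors. Hence $\theta$ is the
identity on $V$, and it takes its values in $V$. So its characteristic polynomial
at this point is $x^{n-2k}(x-1)^{2k}$. The coefficients of the characteristic
polynomial are holomorphic functions on $X$, so it is the same at all points.

Let $F$ and $H$ be the generalized eigenbundles of $\theta$ for the eigenvalues
$1$ and $0$. The transpose of $\theta$ is $\theta^*=\sigma^\flat\pi^\sharp$, so
$\theta\pi^\sharp=\pi^\sharp\theta^*$. It follows that $\pi^\sharp$ maps $F^*$ to
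$F$ and $H^*$ to $H$, that is, $\pi=\pi_F+\pi_H$. As $\theta$ is invertible on
$F$, the image of $\pi^\sharp$ contains $F$, so $\pi_F$ is non-degenerate. Thus
$\pi_H$ vanishes exactly where $\pi$ has rank $2k$.

Let $\sigma_F\in H^0(X,\Lambda^2F^*)\subset H^0(X,\Omega^2_X)$ be the form for
which $\pi^\sharp\sigma_F^\flat$ is the projection onto $F$. It is closed because
$X$ is compact K\"ahler, so its kernel $H$ is involutive. For $s\in\C$,
$s\ne-1$, the gauge transformation by $s\sigma_F$ shows that
$(1+s)^{-1}\pi_F+\pi_H$ is Poisson. Letting $s$ vary, we obtain
$$[\pi_F,\pi_F]=[\pi_F,\pi_H]=[\pi_H,\pi_H]=0 .$$
Finally, $F$ is involutive because it is the image of the anchor of $\pi_F$.
\end{proof}

\begin{cor}[Zeros of Poisson structures]\label{c:zeros}
Let $X$ be a compact K\"ahler manifold with $H^0(X,\Omega^2_X)=0$, for instance a
Fano manifold or a rationally connected projective manifold. Then every
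holomorphic Poisson structure on $X$ has a zero. Moreover, the closure of each
symplectic leaf contains a zero.
\end{cor}
\begin{proof}
The form $\sigma_F$ of Theorem~\ref{thm:Poisson} has rank $2k$ and must vanish.
So $k=0$.
\end{proof}

For a Poisson structure of constant rank, the kernel of the anchor also gives a
spectral sequence converging to Poisson cohomology~\cite{Vai}. Its transgression
measures the transverse variation of the leafwise symplectic form, much as the
transgression of~\cite{GG} measures that of the \v Severa class. On a compact
K\"ahler manifold there is no such variation. Let $H^\bullet_\pi(X)$ denote the
hypercohomology of $(\Lambda^\bullet T_X,[\pi,\cdot])$. For a holomorphic bundle
$W$ with a flat connection along a regular foliation $\F$, let $H^\bullet(\F,W)$
denote the hypercohomology of the leafwise holomorphic de Rham complex with
coefficients in $W$.

\begin{cor}\label{c:cohomology}
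Let $\pi$ have constant positive rank, with symplectic foliation $\F$ and normal
bundle $\nu=T_X/T_\F$, endowed with the Bott connection. Then
$$H^m_\pi(X)\cong\bigoplus_{a+b=m}H^b(\F,\Lambda^a\nu).$$
\end{cor}
\begin{proof}
Here $\pi_H=0$, $F=T_\F$ and $H\cong\nu$. Choose local coordinates $(z,t)$ in
which $F$ is spanned by the $\partial_{z_j}$ and $H$ by the $\partial_{t_j}$.
Since $\sigma_F$ is closed with kernel $H$, its coefficients do not depend on
$t$. Hence $[\pi,\partial_{t_j}]=0$. So $\Lambda^\bullet T_X$ is the direct sum
of the subcomplexes $\Lambda^\bullet F\otimes\Lambda^aH$. The anchor identifies
the $a$-th one with the leafwise de Rham complex of $\Lambda^a\nu$, shifted by
$a$.
\end{proof}

\begin{ex}
Corollary~\ref{c:zeros} fails for non-K\"ahler manifolds. The Jacobian Poisson
structure
$$x^2\,\partial_y\wedge\partial_z+y^2\,\partial_z\wedge\partial_x
+z^2\,\partial_x\wedge\partial_y$$
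on $\C^3$ is invariant under homotheties and vanishes only at the origin. It
descends to a Poisson structure without zeros on the Hopf manifold
$(\C^3\setminus\{0\})/2^{\Z}$, which has no non-zero holomorphic $2$-form.
\end{ex}

\appendix
\section{K\"ahler manifolds of bounded geometry}\label{app}

Here are the two facts about non-compact manifolds that were used in
Section~\ref{s:split}.

\begin{vdef}
A K\"ahler manifold $(M,\omega)$ of dimension $p$ has bounded geometry if there
are constants $r>0$ and $C_0,C_1,\dots$ such that each point is the centre of a
holomorphic chart onto the ball of radius $r$ in $\C^p$ in which
\begin{enumerate}
\item the matrix $(g_{j\bar k})$ of $\omega$ has its eigenvalues in
$[C_0^{-1},C_0]$;
\item for each $l\ge1$, the derivatives of order $l$ of the $g_{j\bar k}$ are
bounded by $C_l$.
\end{enumerate}
A smooth function belongs to $C^\infty_b(M)$ if, for each $l\ge0$, its
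derivatives of order $l$ are bounded uniformly in these charts.
\end{vdef}

Such a manifold is complete, because each chart contains a metric ball of fixed
radius around its centre with compact closure. The following theorem is due to
Cheng and Yau~\cite[Section~4]{CY}; see also~\cite{WY}. For compact $M$ it is the
theorem of Aubin and Yau.

\begin{thm}[Cheng--Yau]\label{thm:CY}
Let $(M,\omega)$ be a K\"ahler manifold of dimension $p$ with bounded geometry.
Let $f\in C^\infty_b(M)$ be real and let $\varepsilon>0$. Then there are a smooth
real function $u$, bounded together with its derivatives of order at most two,
and a constant $C\geq 1$ such that
$$(\omega+\ddb u)^p=e^{\varepsilon u-f}\omega^p,\qquad
C^{-1}\omega\le\omega+\ddb u\le C\omega .$$
\end{thm}

The second fact is Gaffney's form of Stokes' theorem.

\begin{lem}\label{l:Stokes}
Let $\xi$ be a locally Lipschitz vector field on a complete connected Riemannian
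manifold $M$. If $|\xi|$ and $\dv\xi$ are integrable, then $\int_M\dv\xi=0$. On
an oriented manifold the same holds for forms of degree $\dim_\R M-1$ and their
differentials.
\end{lem}
\begin{proof}
Let $r$ be the distance to a point and $\chi_R=\max(0,\min(1,2-r/R))$. This
function is Lipschitz with compact support, and $|d\chi_R|\le1/R$. Hence
$$\Big|\int_M\chi_R\dv\xi\Big|=\Big|\int_M d\chi_R(\xi)\Big|
\le\frac1R\int_M|\xi| .$$
Let $R\to\infty$ and use dominated convergence. The statement for forms follows
by contracting vector fields with the volume form.
\end{proof}

\end{document}
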